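\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\newcommand{\La}{\Lambda}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\mmod}{\mathrm{mod}\mbox{-}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Cok}{Cok}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\udim}{\underline{dim}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
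\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{setup}[theorem]{Setup}
\numberwithin{equation}{section}

\begin{document}

\title{From almost split sequences to Hall polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Ringel's conjecture that every representation-finite algebra over a finite field has Hall polynomials. More generally, in an extension-closed subcategory of finite representation type, the number of extensions with prescribed terms is given by an integer polynomial which is computed from the Auslander-Reiten quiver alone. The base ring need not contain a field. The result applies to Gorenstein projective modules, to submodule categories and to lattices over orders. The proof passes from monomorphisms to modules over the relative stable Auslander algebra, and counts these modules by their radical layers. As applications, the Hall algebra of a representation-finite algebra embeds in a quantum torus, and the local intersection cohomology of its orbit closures vanishes in odd degrees and is determined by the Auslander-Reiten quiver.
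\end{abstract}

\maketitle

\section{Introduction}
Once the indecomposable modules over an Artin algebra $\La$ are known, the next problem is to understand how one module can sit inside another. For a subcategory $\CX$ of $\mmod\La$, this is the study of the category $\CS_{\CX}(\La)$ of monomorphisms $L\to M$ with $L$, $M$ and $M/L$ in $\CX$; see \cite{Kv} for a survey. A classification is rarely possible. For the modules over $k[x]/(x^n)$, Ringel and Schmidmeier \cite{RS} gave one for $n\le 6$, and the problem is wild for $n\ge7$. The case of $\Z/p^6$ was settled only recently by Schlegel \cite{S}.

Over a finite ring one can try to count the embeddings instead. The \emph{Hall number} $h^M_{NL}$ is the number of submodules of $M$ which are isomorphic to $L$ and have quotient isomorphic to $N$. Hall's theorem says that for finite modules over a discrete valuation ring it is a polynomial in the order of the residue field \cite[Chapter II]{M}. Ringel \cite{R1} proved that such \emph{Hall polynomials} exist for representation-directed algebras, and conjectured that they exist for all representation-finite algebras. This has been verified in special cases, among them cyclic serial algebras \cite{Gu,R2}, certain trivial extensions \cite{P} and cluster-tilted algebras \cite{F}. Kasjan and Kosakowska \cite{KK} treated a category of invariant subspaces. To our knowledge, the general case has remained open.

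The purpose of this paper is to prove the conjecture, and to do so for subcategories. Let $R$ be a complete noetherian commutative local ring whose residue field $k$ has $q$ elements, and let $\La$ be a module-finite $R$-algebra. We write $\Ext^1_\La(N,L)_M$ for the set of extension classes with middle term isomorphic to $M$. The \emph{weighted Auslander-Reiten quiver} of $\CX$ is its Auslander-Reiten quiver with its translation, in which a vertex $X$ carries the number $d_X=\dim_k\End(X)/\mathrm{rad}\End(X)$ and an arrow carries the $k$-dimension of the space of irreducible morphisms.

\begin{theorem}\label{A}
Let $\CX\subseteq\mmod\La$ be closed under extensions and direct summands. Assume that $\CX$ has finitely many indecomposable objects up to isomorphism, and that the groups $\Ext^1_\La$ between them are finite. For $L,M,N\in\CX$ there is a polynomial $\varepsilon^M_{NL}\in\Z[T]$ such that
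$$|\Ext^1_\La(N,L)_M|=\varepsilon^M_{NL}(q).$$
It depends only on the weighted Auslander-Reiten quiver of $\CX$ and on the multiplicities of its vertices in $L$, $M$ and $N$.
\end{theorem}

Our starting point is the work of Hafezi \cite{H}. Extending \cite{RZ,E}, he studies $\CS_\CX(\La)$ through the functor $\Psi_\CX$ which sends $L\to M$ to the cokernel of $(-,M)\to(-,M/L)$. For a resolving subcategory of finite representation type, its values are the modules over the relative stable Auslander algebra. We follow it by a second functor:
$$\CS_\CX(\La)\xrightarrow{\ \Psi_\CX\ }\mmod\underline{\CX}\xrightarrow{\ \gr\ }\{\text{graded representations of the mesh relations}\}.$$
All three categories may be wild. Nevertheless, each counting problem reduces to the next one, and the last one has a closed solution. This gives the polynomials by the explicit formulas \eqref{product}, \eqref{pformula}, \eqref{aformula} and \eqref{bformula}. Taking $\CX=\mmod\La$ yields Ringel's conjecture in a strong form.

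\begin{corollary}\label{B}
Let $\La$ be finite and representation-finite. For $L,M,N\in\mmod\La$ there is $\varphi^M_{NL}\in\Z[T]$, depending only on the weighted Auslander-Reiten quiver and the multiplicities, with $h^M_{NL}=\varphi^M_{NL}(q)$. If $R=k$ and $k'$ is a finite extension field of degree prime to all $d_X$, then
$$h^{M\otimes k'}_{N\otimes k',\,L\otimes k'}=\varphi^M_{NL}(|k'|).$$
\end{corollary}

In particular, a non-standard algebra has the same Hall numbers as its standard form. The proof also gives Hall polynomials over a finite algebra of any representation type, for those triples for which $[L]+[N]-[M]$ is a sum of relations given by almost split sequences (Theorem \ref{hall}).

The method has a geometric consequence as well. It extends theorems of Lusztig on nilpotent orbits \cite{L1} and Dynkin quivers \cite{L2}.

\begin{theorem}\label{C}
Let $\La$ be a representation-finite algebra over an algebraically closed field. The local intersection cohomology of every orbit closure in a variety of $\La$-modules vanishes in odd degrees. Its dimensions are determined by the Auslander-Reiten quiver of $\La$.
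\end{theorem}

Several steps have models in the theory of quiver varieties. Formula \eqref{product} is an analogue of the twisted multiplicativity of Nakajima's $t$-analogues of $q$-characters \cite{N}, which were related to Hall algebras in \cite{HL,SS}. Its proof uses projective dimension one in the manner of Reineke's integration map \cite{Re}. The passage to radical layers, which were studied for representable functors in \cite{IT}, takes the place of the torus actions used in \cite{BSV}. Counting solutions of moment map equations by character sums is the method of Hausel \cite{Ha}.

The paper is organized as follows. Section 2 collects what we need about functors and almost split sequences. Section 3 expresses numbers of extensions through numbers of subfunctors of representable functors, and Section 4 computes the latter. In Section 5 we prove Theorem \ref{A} and Corollary \ref{B}, embed the Hall algebra in a quantum torus and give examples. Theorem \ref{C} is proved in Section 6.

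\section{Preliminaries}
\subsection{Functor categories}
Until the end of Section 5, $R$, $k$, $q$ and $\La$ are as in the introduction, and $\CX$ is a full subcategory of $\mmod\La$ closed under extensions and direct summands. It is a Krull-Schmidt category. Let $J$ be its radical and put $\Irr=J/J^2$. For indecomposable $X$, the ring $k_X=\End(X)/J(X,X)$ is a field with $q^{d_X}$ elements.

Let $K$ be the free abelian group on the isomorphism classes of indecomposable objects of $\CX$. The class $[M]\in K$ records the multiplicities of the summands of $M$. For $\alpha,\beta\in K$ put
$$\alpha\cdot\beta=\sum_Xd_X\alpha_X\beta_X .$$

A \emph{functor} is an additive contravariant functor from $\CX$ to abelian groups. The finitely generated projective functors are the representable functors $(-,M)$. The simple functors are $S_X=(-,X)/J(-,X)$ with $X$ indecomposable. We write $J^nF$ for the radical series of a functor $F$.

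The \emph{mass} of a groupoid is the sum of $1/|\Aut x|$ over the isomorphism classes of its objects $x$. If a functor between groupoids has all its fibre groupoids of mass $c$, then the mass of the source is $c$ times the mass of the target.

\subsection{Almost split sequences}
\begin{setup}\label{setup}
Let $I$ be a finite set of pairwise non-isomorphic indecomposable objects of $\CX$ such that each $Z\in I$ has an almost split sequence in $\CX$
$$0\to\tau Z\xrightarrow{f_Z}E_Z\xrightarrow{g_Z}Z\to0 .$$
Regard $\Z^I$ as a subgroup of $K$. For $v\in\Z^I$ put
$$\tau v=\sum_Zv_Z[\tau Z],\qquad\theta v=\sum_Zv_Z[E_Z],\qquad Cv=v-\theta v+\tau v .$$
Let $\CF$ be the category of functors of finite length whose composition factors are among the $S_Z$ with $Z\in I$. Their multiplicities in $F$ form the vector $\udim F\in\N^I$. Thus $|F(M)|=q^{[M]\cdot\udim F}$.
\end{setup}

We use the following standard facts, whose proofs in \cite[Chapters V and VII]{ARS} apply to $\CX$. The almost split sequence gives a projective resolution
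\begin{equation}\label{res}
0\to(-,\tau Z)\to(-,E_Z)\to(-,Z)\to S_Z\to0 .
\end{equation}
Every endomorphism of $Z$ extends to an endomorphism of the sequence, and this induces a $k$-isomorphism $k_Z\cong k_{\tau Z}$, which we treat as an identification. The map $\tau$ is injective on isomorphism classes. Finally, let $Y$ be indecomposable, and let $g_i$ and $f_i$ be the components of $g_Z$ and $f_Z$ at the copies of $Y$ in a decomposition of $E_Z$. Then the $g_i$ form a $k_Y$-basis of $\Irr(Y,Z)$, and the $f_i$ form a $k_Y$-basis of $\Irr(\tau Z,Y)$.

\begin{lemma}\label{resolution}
Let $F\in\CF$ and $v=\udim F$. Every epimorphism $(-,N)\to F$ extends to a resolution
$$0\to(-,A)\to(-,B)\to(-,N)\to F\to0,$$
and every such resolution has the following properties.
\begin{itemize}
\item[$(1)$] The sequence $0\to A\to B\to N\to0$ is exact, and $[N]-[B]+[A]=Cv$.
\item[$(2)$] For $L\in\CX$, the cokernel of $\Hom(B,L)\to\Hom(A,L)$ has order $q^{[L]\cdot\tau v}$.
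\end{itemize}
\end{lemma}
\begin{proof}
By \eqref{res} and the horseshoe lemma, $F$ has a resolution by three representable functors. Schanuel's lemma gives the first assertion. The complex in $\CX$ underlying the horseshoe resolution has a degreewise split filtration whose factors are the almost split sequences, the one ending in $Z$ occurring $v_Z$ times. This proves (1) for that resolution. Applying $\Hom(-,L)$ to the almost split sequence gives a complex whose only cohomology is $\Hom(\tau Z,L)/J(\tau Z,L)$, in the last place. This proves (2) for that resolution. Both properties pass to any other resolution by homotopy equivalence and Schanuel's lemma.
\end{proof}

For $\xi\in\Ext^1_\La(N,L)$ choose a representative $0\to L\to M_\xi\to N\to0$. Its \emph{defect} is
$$D_\xi=\Cok\big((-,M_\xi)\to(-,N)\big)\subseteq\Ext^1_\La(-,L).$$
This is $\Psi_\CX(L\to M_\xi)$ in the notation of \cite{H}. If $D_\xi\in\CF$, then Lemma \ref{resolution} gives
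\begin{equation}\label{middle}
[M_\xi]=[L]+[N]-C\udim D_\xi .
\end{equation}

\begin{lemma}\label{finitetype}
Under the hypotheses of Theorem \ref{A}, the set $I$ of all indecomposable objects which are not $\Ext$-projective in $\CX$ satisfies Setup \ref{setup}, and every defect lies in $\CF$.
\end{lemma}
\begin{proof}
Let $Z\in I$. The covariant functor $\Ext^1_\La(Z,-)$ on $\CX$ is non-zero and has finite length. Choose a non-zero element $\xi\in\Ext^1_\La(Z,L)$ of its socle, with $L$ indecomposable. Then $L\to M_\xi$ is left almost split. Suppose that $h\in J(X,Z)$ and $h^*\xi\ne0$. The monomorphism of $h^*\xi$ factors through that of $\xi$, so $\xi=(hh')^*\xi$ for some $h':Z\to X$. Since $1-hh'$ is invertible, $\xi=0$, a contradiction. Hence $\xi$ is almost split. The last assertion holds because a defect has finite values and vanishes on the $\Ext$-projective objects.
\end{proof}

\subsection{Unramified extensions}\label{basechange}
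Let $R'=R[x]/(f)$, where $f$ is monic of degree $m$ and irreducible over $k$. This is a separable local $R$-algebra whose residue field has $q^m$ elements. Write $X'=X\otimes_RR'$. Let $\CX'$ consist of the $\La'$-modules whose restriction to $\La$ lies in $\CX$. It is closed under extensions and summands. By separability, each of its objects is a summand of some $X'$ with $X\in\CX$, and $J(X',Y')=J(X,Y)\otimes_RR'$. The groups $\Hom$ and $\Ext^1$ also commute with this extension.

It follows that if $m$ is prime to $d_X$, then $X'$ is indecomposable and $d_{X'}=d_X$. Non-isomorphic objects remain non-isomorphic, and an almost split sequence remains almost split if its end terms remain indecomposable. Therefore, for all $m$ prime to the finitely many $d_X$ involved, the numerical data $d,\theta,\tau$ of Setup \ref{setup} and the classes of finitely many given objects are unchanged, while $q$ is replaced by $q^m$.

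Our formulas will be values at $T=q$ of elements of the ring
$$\mathbb{O}=\Z[T,\,T^{-1},\,(T^j-1)^{-1}:j\ge1].$$

\begin{lemma}\label{integral}
An element of $\mathbb O$ which takes integer values at infinitely many positive integers belongs to $\Z[T]$.
\end{lemma}
\begin{proof}
The element has a monic denominator $b\in\Z[T]$. So it equals $a+r/b$ with $a,r\in\Z[T]$ and $\deg r<\deg b$. Now $r/b$ tends to zero and takes integer values at infinitely many positive integers. Hence $r=0$.
\end{proof}

\section{A product formula}
We work in Setup \ref{setup}. For $v\in\N^I$ and $L,M,N\in\CX$ put
\begin{align*}
e_v(N,L)&=\#\{\xi\in\Ext^1_\La(N,L):D_\xi\in\CF,\ \udim D_\xi=v\},\\
p_v([M])&=\#\{U\subseteq(-,M):(-,M)/U\in\CF,\ \udim\,(-,M)/U=v\}.
\end{align*}
Put $p_v(w)=0$ if $w\in K$ has a negative coefficient. The numbers $p_v$ are finite, since \eqref{res} shows that $\CF$ has finitely many isomorphism classes of each dimension vector. The proof below shows that the $e_v$ are finite too.

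\begin{theorem}\label{productthm}
For $L,N\in\CX$ and $v\in\N^I$,
\begin{equation}\label{product}
\begin{split}
\sum_{0\le u\le v}&e_u(N,L)\;p_{v-u}([L]+[N]-Cu)\\
&=\sum_{v'+v''=v}q^{[L]\cdot\tau v''+([N]-Cv'')\cdot v'}\,p_{v'}([L])\,p_{v''}([N]).
\end{split}
\end{equation}
\end{theorem}
\begin{proof}
Consider pairs $(\xi,U)$ with $\xi\in\Ext^1_\La(N,L)$ and $U\subseteq(-,M_\xi)$. Let $U'=U\cap(-,L)$, and let $U''$ be the image of $U$ in $(-,N)$. With $F'=(-,L)/U'$ and $F''=(-,N)/U''$ there is an exact sequence
$$0\to F'\to(-,M_\xi)/U\to F''\to D_\xi\to0 .$$
By \eqref{middle}, the left side of \eqref{product} therefore counts the pairs for which $F',F''\in\CF$ and $\udim F'+\udim F''=v$.

Fix $U'$ and $U''$, with quotients of dimension vectors $v'$ and $v''$. We count the pairs $(\xi,U)$ which give rise to them. Lemma \ref{resolution} provides an exact sequence
$$0\to A\xrightarrow{a}B\xrightarrow{b}N\to0\qquad\text{with}\quad U''=\im(-,b).$$
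If $U$ exists, then $b$ lifts to a morphism $\tilde b:B\to M_\xi$. By the long exact sequence for $\Hom(-,L)$, sending $\xi$ to the class of $\tilde ba:A\to L$ is a bijection from the set of those $\xi$ for which $b$ lifts onto
$$Q=\Cok\big(\Hom(B,L)\to\Hom(A,L)\big).$$

Fix such a $\xi$. Every $U$ that we want has the form $U'+\im(-,\tilde b)$ for some lift $\tilde b$. This functor meets $(-,L)$ in $U'+\im(-,\tilde ba)$, so the condition on the lift is $\tilde ba\in U'(A)$. Two lifts satisfying it give the same $U$ if and only if their difference lies in $U'(B)$. All lifts form a coset of $\Hom(B,L)$. Consequently $U$ exists if and only if the class of $\xi$ lies in the kernel of the surjection
$$Q\to\Cok F'(a),$$
and in that case there are $|\Ker F'(a)|$ choices for $U$. The number of pairs is thus
$$|Q|\,\frac{|\Ker F'(a)|}{|\Cok F'(a)|}=|Q|\,\frac{|F'(B)|}{|F'(A)|}=q^{[L]\cdot\tau v''+([N]-Cv'')\cdot v'},$$
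by Lemma \ref{resolution}. Summing over $U'$ and $U''$ gives \eqref{product}.
\end{proof}

\section{Radical layers}
In this section we compute the numbers $p_v(w)$. A bold letter $\bv=(v_0,v_1,\dots)$ denotes a sequence in $\N^I$ with finitely many non-zero terms. Put $v_{\ge n}=\sum_{m\ge n}v_m$ and
\begin{align*}
\rho(\bv)&=\sum_n\big(\theta v_n\cdot v_{\ge n+2}-\tau v_n\cdot v_{\ge n+3}-v_n\cdot v_{\ge n+1}\big),\\
\lambda(\bu,\bv)&=\sum_n\big(\theta u_n\cdot v_{n+1}-\tau u_n\cdot v_{n+2}-u_n\cdot v_n\big).
\end{align*}

\subsection{Mesh representations}
\begin{definition}
A \emph{graded representation} $G$ of dimension $\bv$ consists of semisimple functors $G_n\in\CF$ with $\udim G_n=v_n$, and of $k_X$-linear structure maps
$$G_n(Y)\otimes_{k_Y}\Irr(X,Y)\to G_{n+1}(X)\qquad(X,Y\in I,\ n\ge0).$$
By additivity, every radical morphism $h:X\to Y$ of $\CX$ induces maps $G(h):G_n(Y)\to G_{n+1}(X)$. We call $G$ a \emph{mesh representation} if
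\begin{equation}\label{mesh}
G(f_Z)G(g_Z):G_n(Z)\to G_{n+2}(\tau Z)
\end{equation}
is zero for all $Z\in I$ and $n\ge0$.
\end{definition}

A \emph{basis} of $G$ is a union of $k_Z$-bases of the spaces $G_n(Z)$. The facts recalled after Setup \ref{setup} have three consequences.
\begin{itemize}
\item[(i)] Giving the structure maps amounts to giving an arbitrary element $G(g_Z)x$ of $G_{n+1}(E_Z)$ for each basis vector $x\in G_n(Z)$.
\item[(ii)] The map \eqref{mesh} is $k_Z$-linear, since endomorphisms of $Z$ extend to the almost split sequence. So its vanishing can be tested on a basis.
\item[(iii)] If $G$ is generated by $G_0$, then $G(f_Z):G_n(E_Z)\to G_{n+1}(\tau Z)$ is surjective for all $n\ge0$. Indeed, every radical morphism starting in $\tau Z$ factors through $f_Z$. For the same reason $F(f_Z)$ maps $J^nF(E_Z)$ onto $J^{n+1}F(\tau Z)$ for every $F\in\CF$.
\end{itemize}

Let $\mathsf b_\bv$ be the mass of the groupoid of mesh representations of dimension $\bv$. Let $\mathsf a_\bv$ be the mass of those which are generated by $G_0$.

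\begin{construction}
For $F\in\CF$, let $\gr F$ have the terms $J^nF/J^{n+1}F$, with the structure maps induced by $F$. It is a mesh representation because $g_Zf_Z=0$, and it is generated in degree $0$.
\end{construction}

The next lemma is the reason why our counts depend only on the Auslander-Reiten quiver.

\begin{lemma}\label{lifting}
Let $G$ be a mesh representation of dimension $\bv$ generated by $G_0$. The groupoid of pairs $(F,\iota)$, with $F\in\CF$ and $\iota:\gr F\cong G$, has mass $q^{\rho(\bv)}$.
\end{lemma}
\begin{proof}
We use induction on the number of non-zero terms of $\bv$, the case $G=0$ being clear. Let $G^+$ be the mesh representation with $G^+_n=G_{n+1}$. It is generated in degree $0$. Sending $F$ to $JF$ defines a functor from pairs for $G$ to pairs for $G^+$.

Fix a pair $(H,\iota^+)$ for $G^+$, so that $H/JH=G_1$. The fibre over it is the groupoid of extensions
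$$0\to H\to F\to G_0\to0$$
which induce the given structure maps from $G_0$ to $G_1$. Note that such an extension satisfies $JF=H$, because $G_0$ generates $G_1$.

Choose a basis of $G_0$. By \eqref{res}, the extensions are described by cocycles: for each basis vector $x\in G_0(Z)$ one chooses $y_x\in H(E_Z)$ with $H(f_Z)y_x=0$. Here $y_x=F(g_Z)\tilde x$ for a lift $\tilde x$ of $x$. The isomorphisms of extensions come from the action of $\prod_xH(Z)$, which changes the lifts. By (i), the condition on the structure maps says that $y_x$ reduces to $G(g_Z)x\in G_1(E_Z)$.

Let $y\in H(E_Z)$ be any element with this reduction. The mesh relation of $G$ says that $H(f_Z)y\in J^2H(\tau Z)$. By (iii), we can correct $y$ by an element of $JH(E_Z)$ to obtain a cocycle, and the number of ways to do so is $|JH(E_Z)|/|J^2H(\tau Z)|$. The mass of the fibre is therefore
$$\prod_x\frac{|JH(E_Z)|}{|J^2H(\tau Z)|\,|H(Z)|}=q^{\theta v_0\cdot v_{\ge2}-\tau v_0\cdot v_{\ge3}-v_0\cdot v_{\ge1}} .$$
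This does not depend on $H$, and the induction is complete.
\end{proof}

\begin{proposition}
For $w=[M]$ and $u\in\N^I$ put
$$\sigma(w,u)=\prod_{Z\in I}\ \prod_{j=0}^{u_Z-1}\big(q^{d_Zw_Z}-q^{d_Zj}\big).$$
Then
\begin{equation}\label{pformula}
p_v(w)=\sum_{\bv:\ v_{\ge0}=v}q^{\rho(\bv)+w\cdot v_{\ge1}}\,\sigma(w,v_0)\,\mathsf a_\bv .
\end{equation}
The sum may be restricted to the finitely many $\bv$ in which no zero term precedes a non-zero one.
\end{proposition}
\begin{proof}
The number of subfunctors of $(-,M)$ with quotient isomorphic to $F$ is the number of epimorphisms $(-,M)\to F$ divided by $|\Aut F|$. A morphism to $F$ is an epimorphism if and only if its composite with $F\to F/JF$ is one. So if $\gr F$ has dimension $\bv$, there are $q^{w\cdot v_{\ge1}}\sigma(w,v_0)$ epimorphisms. By Lemma \ref{lifting}, these $F$ have total mass $q^{\rho(\bv)}\mathsf a_\bv$.
\end{proof}

\subsection{The number of mesh representations}
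We first express $\mathsf a$ through $\mathsf b$.

\begin{lemma}\label{generated}
For every $\bv$,
\begin{equation}\label{aformula}
\mathsf b_\bv=\sum_{\bv'+\bv''=\bv,\ v''_0=0}q^{\lambda(\bv'',\bv')}\,\mathsf a_{\bv'}\,\mathsf b_{\bv''} .
\end{equation}
\end{lemma}
\begin{proof}
A mesh representation $G$ has a unique subrepresentation $G'$ which is generated in degree $0$ and whose quotient $G''$ vanishes in degree $0$. Fix $G'$ and $G''$, of dimensions $\bv'$ and $\bv''$. We count the mesh representations on the terms $G'_n\oplus G''_n$ which have $G'$ as subrepresentation and $G''$ as quotient.

By (i), we must choose an element $y_x\in G'_{n+1}(E_Z)$ for each basis vector $x\in G''_n(Z)$. We make these choices in order of decreasing $n$. The mesh relation at $x$ prescribes $G'(f_Z)y_x\in G'_{n+2}(\tau Z)$ in terms of the choices already made in degree $n+1$. By (iii) this equation has $|G'_{n+1}(E_Z)|/|G'_{n+2}(\tau Z)|$ solutions, and by (ii) there are no further conditions. Changes of the splitting form the group $\prod_n\Hom(G''_n,G'_n)$. Dividing by its order, we find that the extensions of $G''$ by $G'$ have mass $q^{\lambda(\bv'',\bv')}$.
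\end{proof}

It remains to find $\mathsf b_\bv$. A \emph{segment} is a subset of $I\times\N$ of the form
$$s=\{(Z,n),(\tau Z,n+2),\dots,(\tau^lZ,n+2l)\},\qquad l\ge0 .$$
Put $d_s=d_Z$, $s^-=n$ and $s^+=n+2l$. For segments $s$ and $t$, put $\gamma(s,t)=d_s$ if $s\cap t\neq\emptyset$, $s^-\le t^-$ and $s^+\le t^+$. Otherwise put $\gamma(s,t)=0$.

A \emph{link} between $s$ and $t$ is a pair $((Y,n),(X,n+1))$ with one member in $s$ and the other in $t$. Its \emph{degree} is $n$ and its \emph{weight} is $\dim_k\Irr(X,Y)=[E_Y]\cdot[X]$. There is at most one link in each degree, and the degrees which occur form an interval. Two successive links have the form
\begin{equation}\label{links}
((Z,n),(Y,n+1)),\qquad((Y,n+1),(\tau Z,n+2)),
\end{equation}
so they have the same weight. If there are $e$ links, of weight $a$, put $\beta(s,t)=a\lceil e/2\rceil$. This is $0$ if there are no links, and in particular if $s=t$.

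\begin{lemma}\label{fourier}
For every $\bv$,
\begin{equation}\label{bformula}
\mathsf b_\bv=q^{-\sum_n\tau v_n\cdot v_{n+2}}\sum_{(m_s)}\frac{q^{\sum_{s,t}m_sm_t\left(\frac12\beta(s,t)-\gamma(s,t)\right)}}{\prod_s\prod_{j=1}^{m_s}(1-q^{-d_sj})}.
\end{equation}
Here $(m_s)$ runs through the families of non-negative integers, indexed by segments, such that $\sum_{s\ni(Z,n)}m_s=(v_n)_Z$ for all $(Z,n)$.
\end{lemma}
\begin{proof}
Fix the terms $G_n$, and let $W$ be the $k$-space of all systems of structure maps. The maps \eqref{mesh} define
$$\mu:W\to W'=\bigoplus_{Z,n}\Hom_{k_Z}(G_n(Z),G_{n+2}(\tau Z)),$$
and $\mathsf b_\bv=|\mu^{-1}(0)|/\prod_n|\Aut G_n|$. Since $k_Z/k$ is separable, the trace over $k$ identifies the dual of $W'$ with the space of families $\phi$ of $k_Z$-linear maps $G_{n+2}(\tau Z)\to G_n(Z)$. Let $\psi$ be a non-trivial additive character of $k$. Orthogonality of characters gives
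$$|\mu^{-1}(0)|=\frac1{|W'|}\sum_\phi\Sigma(\phi),\qquad\Sigma(\phi)=\sum_{b\in W}\psi(\tr\phi\mu(b)).$$
The number $\Sigma(\phi)$ is constant on the orbits of $\prod_n\Aut G_n$. Hence
\begin{equation}\label{orbits}
\mathsf b_\bv=q^{-\sum_n\tau v_n\cdot v_{n+2}}\sum_{[\phi]}\frac{\Sigma(\phi)}{|\Aut\phi|}.
\end{equation}

A family $\phi$ is a representation of the quiver with vertices $I\times\N$ and arrows $(\tau Z,n+2)\to(Z,n)$. The components of this quiver are linearly oriented of type $A$, and each has its own field $k_Z$. So $\phi$ is a direct sum of interval representations, which are indexed by segments, and its orbit is determined by their multiplicities $m_s$. The space of morphisms from the interval $s$ to the interval $t$ has $k$-dimension $\gamma(s,t)$. Therefore
$$|\Aut\phi|=q^{\sum_{s,t}m_sm_t\gamma(s,t)}\prod_s\prod_{j=1}^{m_s}(1-q^{-d_sj}).$$

To compute $\Sigma(\phi)$, take a basis adapted to the decomposition, so that $\phi$ sends each basis vector to a basis vector or to zero. For basis vectors $x\in G_n(Y)$ and $y\in G_{n+1}(X)$, the element $b$ has a component
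$$b_{xy}\in\Hom_{k_X}(\Irr(X,Y),k_X),$$
and these components are independent coordinates on $W$. Then $\tr\phi\mu(b)$ is the sum, over all basis vectors $x\in G_n(Z)$, $y\in G_{n+1}(Y)$ and $z\in G_{n+2}(\tau Z)$ with $\phi(z)=x$, of
$$\langle b_{xy},b_{yz}\rangle=\mathrm{Tr}_{k_{\tau Z}/k}\;b_{yz}\Big(\sum_ib_{xy}(g_i)f_i\Big).$$
Here $g_i$ and $f_i$ are the components of $g_Z$ and $f_Z$ at the copies of $Y$. Since both families are $k_Y$-bases, $b_{xy}\mapsto\sum_ib_{xy}(g_i)f_i$ is a bijection onto $\Irr(\tau Z,Y)$. So the $k$-bilinear pairing $\langle-,-\rangle$ is perfect.

Each coordinate of $b$ belongs to one link between two interval summands, and the pairings join exactly the successive links \eqref{links}. Thus $\Sigma(\phi)$ is a product over the unordered pairs of interval summands. A pair with $e$ links of weight $a$ contributes
$$\sum_{b_1,\dots,b_e}\psi\big(\langle b_1,b_2\rangle+\dots+\langle b_{e-1},b_e\rangle\big).$$
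Summing over $b_1$ gives a factor $q^a$ and, if $e\ge2$, forces $b_2=0$. By induction the contribution is $q^{a\lceil e/2\rceil}$. Hence $\Sigma(\phi)=q^{\frac12\sum_{s,t}m_sm_t\beta(s,t)}$, and \eqref{orbits} becomes \eqref{bformula}.
\end{proof}

\section{Hall polynomials}
\begin{theorem}\label{main}
In Setup \ref{setup}, let $L,N\in\CX$ and $v\in\N^I$. There is a polynomial $\mathbf e_v\in\Z[T]$, depending only on $d,\theta,\tau,[L],[N]$ and $v$, such that $e_v(N,L)=\mathbf e_v(q)$.
\end{theorem}
\begin{proof}
Formula \eqref{bformula} expresses $\mathsf b_\bv$ as the value at $q$ of an element of $\mathbb O$ which depends only on the numerical data. The term $\bv''=0$ of \eqref{aformula} is $\mathsf a_\bv$, so by induction the same holds for $\mathsf a_\bv$. By \eqref{pformula} it holds for $p_v(w)$.

If $[L]+[N]-Cv$ has a negative coefficient, then $e_v(N,L)=0$ by \eqref{middle}, and we put $\mathbf e_v=0$. Otherwise the term $u=v$ of \eqref{product} is $e_v(N,L)$. By induction on $v$ we obtain an element $\mathbf e_v\in\mathbb O$, depending only on the numerical data, with $e_v(N,L)=\mathbf e_v(q)$. Applying this to the extensions of Subsection \ref{basechange}, we see that $\mathbf e_v(q^m)$ is an integer for infinitely many $m$. Lemma \ref{integral} finishes the proof.
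\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Choose $I$ as in Lemma \ref{finitetype}. The weighted Auslander-Reiten quiver determines $d$, $\theta$ and $\tau$. By \eqref{middle},
$$|\Ext^1_\La(N,L)_M|=\sum_{v:\ Cv=[L]+[N]-[M]}\mathbf e_v(q).$$
We have $e_v(N,L)=0$ unless $v\le\udim\Ext^1_\La(-,L)$. This bound is unchanged by the extensions of Subsection \ref{basechange}, so outside it $\mathbf e_v$ has infinitely many roots and is zero. Hence the sum of the $\mathbf e_v$ above is finite, and it is the required polynomial.
\end{proof}

Now assume that $\La$ is finite. Define a bilinear form on $K$ by $|\Hom(X,Y)|=q^{\langle[X],[Y]\rangle}$. Applying $\Hom$ to almost split sequences gives
\begin{equation}\label{form}
\langle w,Cv\rangle=w\cdot v,\qquad\langle Cv,w\rangle=w\cdot\tau v .
\end{equation}
In the next theorem $\CX$ may have any representation type.

\begin{theorem}\label{hall}
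Let $\La$ be finite. In Setup \ref{setup}, let $L,M,N\in\CX$ satisfy $[L]+[N]-[M]=Cv$ with $v\in\N^I$. There is $\varphi^M_{NL}\in\Z[T]$ with $h^M_{NL}=\varphi^M_{NL}(q)$. It depends only on $d,\theta,\tau,[L],[N],v$ and $\langle[L],[N]\rangle$. After an unramified extension of degree $m$ prime to the $d_X$ involved, the Hall number is $\varphi^M_{NL}(q^m)$.
\end{theorem}
\begin{proof}
If $M_\xi\cong M$, then $|D_\xi(X)|=q^{[X]\cdot v}$ for all $X$, by \eqref{form}. So $D_\xi\in\CF$ and $\udim D_\xi=v$. Together with \eqref{middle} this shows that $|\Ext^1_\La(N,L)_M|=\mathbf e_v(q)$. Riedtmann's formula \cite{Rd2} states that
$$h^M_{NL}=\frac{|\Ext^1_\La(N,L)_M|}{|\Hom(N,L)|}\cdot\frac{|\Aut M|}{|\Aut N|\,|\Aut L|}.$$
An object of class $w$ has $q^{\langle w,w\rangle}\prod_X\prod_{j=1}^{w_X}(1-q^{-d_Xj})$ automorphisms. By \eqref{form}, the powers of $q$ which involve the form $\langle-,-\rangle$ combine to the exponent
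$$\langle[L],[N]\rangle-([L]+[N])\cdot\tau v-[M]\cdot v .$$
So $h^M_{NL}$ is the value at $q$ of an element of $\mathbb O$ depending only on the stated data. Subsection \ref{basechange} and Lemma \ref{integral} give the remaining assertions.
\end{proof}

\begin{proof}[Proof of Corollary \ref{B}]
Take $\CX=\mmod\La$ and $I$ as in Lemma \ref{finitetype}. If $[L]+[N]-[M]\notin C\N^I$, then the Hall number vanishes by \eqref{middle}, also after the extensions considered. Otherwise Theorem \ref{hall} applies. It remains to see that the quiver determines the form $\langle-,-\rangle$. For an indecomposable projective module $Y$ we have $\langle w,[Y]-[\mathrm{rad}\,Y]\rangle=w\cdot[Y]$, and $[\mathrm{rad}\,Y]$ is read off from the arrows ending in $Y$. Together with the first identity of \eqref{form}, this says that the matrix of the form, multiplied by a square matrix determined by the quiver, is $\mathrm{diag}(d_X)$.
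\end{proof}

For finite $\La$, the \emph{Hall algebra} of $\CX$ is the $\mathbb Q$-algebra with a basis $x_M$ indexed by isomorphism classes, and with product
$$x_Nx_L=\sum_M\frac{|\Ext^1_\La(N,L)_M|}{|\Hom(N,L)|}\,x_M .$$
Its structure constants in the basis $x_M/|\Aut M|$ are the Hall numbers. Let $\mathbb T$ be the quantum torus with basis $y^\alpha$, $\alpha\in K$, and product $y^\alpha y^\beta=q^{-\langle\alpha,\beta\rangle}y^{\alpha+\beta}$.

\begin{corollary}
If $\La$ is finite and $\CX$ has finite representation type, then
$$x_M\mapsto\sum_vp_v([M])\,y^{[M]-Cv}$$
is an injective algebra homomorphism from the Hall algebra of $\CX$ to $\mathbb T$.
\end{corollary}
\begin{proof}
Take $I$ as in Lemma \ref{finitetype}. The sums are finite because $(-,M)$ has finite length. By \eqref{form}, the exponent in \eqref{product} equals
$$\langle[N],[L]\rangle-\langle[N]-Cv'',[L]-Cv'\rangle .$$
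So \eqref{product} says that the map is multiplicative. By \eqref{form} again, $C$ is injective, so $C\N^I$ defines a partial order on $K$. The image of $x_M$ has leading term $y^{[M]}$ for this order, which proves injectivity.
\end{proof}

\begin{example}
Theorem \ref{A} applies to the Gorenstein projective modules over every CM-finite algebra over a finite field. It applies to the lattices over every $\Z_p$-order of finite lattice type in a semisimple algebra. It also applies to the submodule categories of $\Z/p^n$ and $\mathbb F_p[x]/(x^n)$ for $n\le5$. These have the same Auslander-Reiten quiver for all $p$ \cite[(0.2)]{RS}. So their extensions are counted by the same polynomials in $p$.
\end{example}

\begin{example}
Let $\La=\Z/p^4$, $q=p$ and $X_i=\Z/p^i$. Then $I=\{X_1,X_2,X_3\}$, $\tau$ is the identity, and $E_{X_i}=X_{i-1}\oplus X_{i+1}$. Write elements of $\N^I$ as triples of digits, and take $L=N=X_2$. The class $2[X_2]-Cu$ is non-negative for $u=000,010,121$, and it then represents $X_2^2$, $X_1\oplus X_3$ and $X_4$, respectively.

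The number $p_v([X_2])$ is $1$ for $v=000,010,110,011,111,121$, and $0$ otherwise. Formula \eqref{pformula} gives
$$p_{010}(2[X_2])=q+1,\qquad p_{111}([X_1]+[X_3])=3q+1,$$
$$p_{121}(2[X_2])=(q+1)^2+q(q+1).$$
The last two summands come from the layers $(020,101)$ and $(010,101,010)$. Since $e_{000}=1$, formula \eqref{product} reads
$$(q+1)+e_{010}=2q,\qquad(2q^2+3q+1)+(3q+1)e_{010}+e_{121}=6q^2 .$$
Thus $e_{010}=q-1$ and $e_{121}=q^2-q$. These are indeed the numbers of elements of order $p$ and $p^2$ in $\Ext^1_\La(X_2,X_2)=\Z/p^2$.
\end{example}

\section{Orbit closures}
In this section $k$ is an algebraically closed field, $\La$ is a representation-finite $k$-algebra, $\CX=\mmod\La$, and $I$ consists of the indecomposable non-projective modules. All $d_X$ are $1$. Lemma \ref{resolution}, the identities \eqref{form}, facts (i)--(iii) and the determination of $\langle-,-\rangle$ in the proof of Corollary \ref{B} remain valid, with dimensions in place of exponents of $q$. Cohomology has coefficients in $\overline{\mathbb Q}_\ell$, where $\ell$ is invertible in $k$.

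Let $\mathbf p_{v,w}\in\mathbb O$ be defined by \eqref{pformula}, \eqref{aformula} and \eqref{bformula} with $T$ in place of $q$. Let $Y_v(N)$ be the projective variety of subfunctors of $(-,N)$ whose quotient lies in $\CF$ and has dimension vector $v$.

\begin{proposition}\label{even}
The odd cohomology of $Y_v(N)$ vanishes, and
$$\sum_i\dim H^{2i}(Y_v(N))\,T^i=\mathbf p_{v,[N]}(T).$$
\end{proposition}
\begin{proof}
Put $w=[N]$. Stratify $Y_v(N)$ into the locally closed subsets $Y_\bv$ on which the radical layers of the quotient have dimension $\bv$. Fix $\bv$ and semisimple functors $G_n$ of dimensions $v_n$.

Let $\CA$ be the scheme of mesh representations on the $G_n$ which are generated by $G_0$, together with an epimorphism $(-,N)\to G_0$. Choose the structure maps in order of decreasing degree. By (i) and (iii), the mesh relations define a vector bundle at each step, and generation is an open condition. So $\CA$ is smooth. It is a principal $\prod_n\Aut G_n$-bundle over the scheme $Y^{\gr}_\bv$ of quotients of dimension $\bv$ of the mesh representation freely generated by the top of $(-,N)$ in degree $0$. The latter scheme is closed in a product of Grassmannians. Hence it is smooth and projective.

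To write down the equations, we choose bases of the spaces $\Irr$, and we may choose them separately in each degree. Proceeding by increasing $n$, take the basis of $\Irr(\tau Z,Y)$ used in degree $n+1$ to be dual, with respect to the tensor $\sum_ig_i\otimes f_i$, to the basis of $\Irr(Y,Z)$ used in degree $n$. All coefficients of the mesh relations are then $1$. The preceding paragraph now shows that $Y_\bv^{\gr}$ is a geometric fibre of a smooth projective scheme over $\Z$.

The proofs of Lemmas \ref{generated} and \ref{fourier} use only these relations. So this scheme has $\sigma(w,v_0)\mathsf a_\bv$ points over $\mathbb F_q$, for every $q$. By Lemma \ref{integral} this number is a polynomial in $q$. By Deligne's theorem \cite{D}, the Frobenius eigenvalues on $H^i$ of a smooth projective variety over $\mathbb F_q$ have absolute value $q^{i/2}$. The trace formula and smooth proper base change therefore show that $Y^{\gr}_\bv$ has only even cohomology, and that this polynomial is its Poincar\'e polynomial.

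Next let $\widetilde\CA$ be the variety of functors $F$ on the spaces $\bigoplus_nG_n(X)$ whose radical series is $J^nF=\bigoplus_{m\ge n}G_m$, together with an epimorphism $(-,N)\to F$. It is a principal bundle over $Y_\bv$ under the group of filtered automorphisms of these spaces. The structure of $F$ is given, layer by layer, by the cocycles $y_x$ in the proof of Lemma \ref{lifting}. They are the solutions of linear equations whose linear parts are surjective. So $\gr:\widetilde\CA\to\CA$ is a tower of affine bundles.

This map descends to a smooth morphism $Y_\bv\to Y_\bv^{\gr}$ of relative dimension $r=\rho(\bv)+w\cdot v_{\ge1}$. Each fibre is the base of a principal bundle whose group is connected unipotent and whose total space is a tower of affine bundles over a point. Thus each fibre has the compactly supported cohomology of $\mathbb A^r$, and the trace map gives
$$H^i_c(Y_\bv)\cong H^{i-2r}(Y_\bv^{\gr}).$$
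All these groups lie in even degrees, so the long exact sequences of the stratification break into short ones. Adding the Poincar\'e polynomials gives \eqref{pformula}.
\end{proof}

We apply this to the desingularization of an orbit closure due to Zwara \cite{Z}; see also \cite{CS}. We include the properties that we need.

\begin{construction}
Let $M$ be a module of dimension $d$, with orbit $\CO_M$ in the variety of $\La$-module structures on $k^d$. Let $\widetilde\CO_M$ be the variety of pairs $(N,U)$, where $N$ is such a structure and $U\subseteq(-,N)$ satisfies $\dim U(X)=\dim\Hom(X,M)$ for all $X$. The projection $\pi(N,U)=N$ is projective and $\mathrm{GL}_d$-equivariant. We have $U(\La)=N$, so $(-,N)/U$ lies in $\CF$. If $v$ is its dimension vector, then $[N]-[M]=Cv$, by \eqref{form} and the non-degeneracy of $\langle-,-\rangle$. Hence $\pi^{-1}(N)=Y_v(N)$. In particular $\pi$ is bijective over $\CO_M$.

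Choosing bases of the $U(Z)$, $Z\in I$, gives a principal bundle over $\widetilde\CO_M$. It is the open part of a module variety of the Auslander algebra on which the canonical map $U\to(-,U(\La))$ is injective. By Lemma \ref{resolution}, each of its points has a resolution
$$0\to(-,A)\to(-,A)\oplus(-,M)\to U\to0 .$$
Such a sequence implies that $U$ lies in the orbit closure of $(-,M)$ \cite{Rd1}. It also gives $\Ext^2(U,U)=0$, which implies that $U$ is a smooth point \cite{Ge}. So $\widetilde\CO_M$ is smooth and irreducible, and the image of $\pi$ is $\overline{\CO}_M$.
\end{construction}

\begin{proof}[Proof of Theorem \ref{C}]
For $N\in\overline\CO_M$, let $\kappa^M_N(t)$ be the Poincar\'e polynomial of the stalk at $N$ of the intersection complex of $\overline\CO_M$, normalized by $\kappa^M_M=1$. Write $[N]-[M]=Cv$. By \eqref{form}, the codimension of $\CO_N$ in $\overline\CO_M$ is
$$c(M,N)=\dim\End N-\dim\End M=[N]\cdot\tau v+[M]\cdot v .$$

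By the decomposition theorem \cite{BBD}, the direct image of the constant sheaf under $\pi$ is a sum of shifted simple perverse sheaves. They are equivariant. There are finitely many orbits and the stabilizers are connected, so these sheaves are the intersection complexes of orbit closures with trivial coefficients. Taking stalks at $N$ and using Proposition \ref{even}, we obtain
$$\mathbf p_{v,[N]}(t^2)=\sum_{L}t^{c(M,L)}\,b^M_L(t)\,\kappa^L_N(t).$$
Here $L$ runs through the isomorphism classes with $N\in\overline\CO_L\subseteq\overline\CO_M$. The multiplicities $b^M_L\in\N[t,t^{-1}]$ do not depend on $N$. They satisfy $b^M_M=1$, and $b^M_L(t)=b^M_L(t^{-1})$ by Verdier duality.

The term $L=M$ is $\kappa^M_N$, and all terms have non-negative coefficients. So $\kappa^M_N$ has no terms of odd degree. If $N\not\cong M$, then by induction on $c(M,N)$ the equation determines
$$\kappa^M_N+t^{c(M,N)}b^M_N .$$
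Since $\deg\kappa^M_N<c(M,N)$ and $b^M_N$ is symmetric, it determines both summands. Finally, $N\in\overline\CO_M$ holds exactly when $[N]-[M]=Cv$ for some $v\in\N^I$ with $\mathbf p_{v,[N]}\ne0$. So all the data of this recursion depend only on the Auslander-Reiten quiver.
\end{proof}

We close with a question. Theorem \ref{hall} counts the sequences whose defect has finite length. For affine quivers, Hubery \cite{Hu} proved that all Hall numbers are polynomial in a suitable sense. Can the product formula be extended to defects of infinite length, so as to give Hall polynomials for all domestic algebras?

\begin{thebibliography}{9999}
\bibitem[ARS]{ARS} {\sc M. Auslander, I. Reiten and S.O. Smal{\o},} {\sl Representation theory of Artin algebras,} Cambridge University Press, 1995.
\bibitem[BBD]{BBD} {\sc A. Beilinson, J. Bernstein and P. Deligne,} {\sl Faisceaux pervers,} Ast\'erisque {\bf 100} (1982).
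\bibitem[BSV]{BSV} {\sc T. Bozec, O. Schiffmann and E. Vasserot,} {\sl On the number of points of nilpotent quiver varieties over finite fields,} Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 53} (2020), 1501--1544.
\bibitem[CS]{CS} {\sc W. Crawley-Boevey and J. Sauter,} {\sl On quiver Grassmannians and orbit closures for representation-finite algebras,} Math. Z. {\bf 285} (2017), 367--395.
\bibitem[D]{D} {\sc P. Deligne,} {\sl La conjecture de Weil I,} Publ. Math. IH\'ES {\bf 43} (1974), 273--307.
\bibitem[E]{E} {\sc \"O. Eir\'iksson,} {\sl From submodule categories to the stable Auslander algebra,} J. Algebra {\bf 486} (2017), 98--118.
\bibitem[F]{F} {\sc C. Fu,} {\sl Hall polynomials for representation-finite cluster-tilted algebras,} arXiv preprint, 2018.
\bibitem[Ge]{Ge} {\sc C. Geiss,} {\sl Geometric methods in representation theory of finite-dimensional algebras,} CMS Conf. Proc. {\bf 19} (1996), 53--63.
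\bibitem[Gu]{Gu} {\sc J.Y. Guo,} {\sl The Hall polynomials of a cyclic serial algebra,} Comm. Algebra {\bf 23} (1995), 743--751.
\bibitem[H]{H} {\sc R. Hafezi,} {\sl From subcategories to the entire module categories,} Forum Math. {\bf 33} (2021), 245--270.
\bibitem[Ha]{Ha} {\sc T. Hausel,} {\sl Kac's conjecture from Nakajima quiver varieties,} Invent. Math. {\bf 181} (2010), 21--37.
\bibitem[HL]{HL} {\sc D. Hernandez and B. Leclerc,} {\sl Quantum Grothendieck rings and derived Hall algebras,} J. Reine Angew. Math. {\bf 701} (2015), 77--126.
\bibitem[Hu]{Hu} {\sc A. Hubery,} {\sl Hall polynomials for affine quivers,} Represent. Theory {\bf 14} (2010), 355--378.
\bibitem[IT]{IT} {\sc K. Igusa and G. Todorov,} {\sl Radical layers of representable functors,} J. Algebra {\bf 89} (1984), 105--147.
\bibitem[KK]{KK} {\sc S. Kasjan and J. Kosakowska,} {\sl The existence of Hall polynomials for $x^2$-bounded invariant subspaces of nilpotent linear operators,} J. Pure Appl. Algebra {\bf 226} (2022).
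\bibitem[Kv]{Kv} {\sc S. Kvamme,} {\sl An introduction to monomorphism categories,} arXiv:2407.17147.
\bibitem[L1]{L1} {\sc G. Lusztig,} {\sl Green polynomials and singularities of unipotent classes,} Adv. Math. {\bf 42} (1981), 169--178.
\bibitem[L2]{L2} {\sc G. Lusztig,} {\sl Canonical bases arising from quantized enveloping algebras,} J. Amer. Math. Soc. {\bf 3} (1990), 447--498.
\bibitem[M]{M} {\sc I.G. Macdonald,} {\sl Symmetric functions and Hall polynomials,} second edition, Oxford University Press, 1995.
\bibitem[N]{N} {\sc H. Nakajima,} {\sl Quiver varieties and $t$-analogs of $q$-characters of quantum affine algebras,} Ann. of Math. {\bf 160} (2004), 1057--1097.
\bibitem[P]{P} {\sc L. Peng,} {\sl Some Hall polynomials for representation-finite trivial extension algebras,} J. Algebra {\bf 197} (1997), 1--13.
\bibitem[Re]{Re} {\sc M. Reineke,} {\sl The Harder-Narasimhan system in quantum groups and cohomology of quiver moduli,} Invent. Math. {\bf 152} (2003), 349--368.
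\bibitem[Rd1]{Rd1} {\sc C. Riedtmann,} {\sl Degenerations for representations of quivers with relations,} Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 19} (1986), 275--301.
\bibitem[Rd2]{Rd2} {\sc C. Riedtmann,} {\sl Lie algebras generated by indecomposables,} J. Algebra {\bf 170} (1994), 526--546.
\bibitem[R1]{R1} {\sc C.M. Ringel,} {\sl Hall algebras,} Banach Center Publ. {\bf 26}, Part 1 (1990), 433--447.
\bibitem[R2]{R2} {\sc C.M. Ringel,} {\sl The composition algebra of a cyclic quiver,} Proc. London Math. Soc. {\bf 66} (1993), 507--537.
\bibitem[RS]{RS} {\sc C.M. Ringel and M. Schmidmeier,} {\sl Invariant subspaces of nilpotent linear operators I,} J. Reine Angew. Math. {\bf 614} (2008), 1--52.
\bibitem[RZ]{RZ} {\sc C.M. Ringel and P. Zhang,} {\sl From submodule categories to preprojective algebras,} Math. Z. {\bf 278} (2014), 55--73.
\bibitem[SS]{SS} {\sc S. Scherotzke and N. Sibilla,} {\sl Quiver varieties and Hall algebras,} Proc. London Math. Soc. {\bf 112} (2016), 1002--1018.
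\bibitem[S]{S} {\sc K. Schlegel,} {\sl A solution to the Birkhoff problem,} arXiv:2611.20099.
\bibitem[Z]{Z} {\sc G. Zwara,} {\sl Unibranch orbit closures in module varieties,} Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 35} (2002), 877--895.
\end{thebibliography}

\end{document}
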